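\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{defi}{Definition}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemm}[defi]{Lemma}
\def\CC{\mathbb{C}}\def\ZZ{\mathbb{Z}}\def\QQ{\mathbb{Q}}
\def\h{\mathfrak{h}}\def\g{\mathfrak{g}}\def\GG{\mathbf{G}}
\def\la{\lambda}\def\La{\Lambda}
\def\Ad{\operatorname{Ad}}\def\ord{\operatorname{ord}}
\def\Spec{\operatorname{Spec}}\def\Red{\operatorname{Red}}
\def\conv{\operatorname{conv}}\def\reg{\mathrm{reg}}
\newcommand{\pa}[2]{\langle #1,#2\rangle}
\newenvironment{pf}{\noindent{\it Proof.}}{\hfill$\square$\vskip .3cm}

\begin{document}
\begin{center}
{\Large\bf Moore--Tachikawa varieties\\[.2em] with outer automorphism twists}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We construct the equivariant topological field theory predicted by Moore and Tachikawa, for every group of diagram automorphisms of a simply laced simple group. Its values are affine varieties with symplectic singularities, and sewing of surfaces is scheme-theoretic Hamiltonian reduction.
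\end{abstract}

\section{Introduction}
Moore and Tachikawa \cite{MT} conjectured that a simply connected complex simple group $G$ defines a two-dimensional topological field theory with values in symplectic varieties. The circle goes to $G$, the disc to $G\times S$, where $S$ is the Kostant slice, and sewing goes to Hamiltonian reduction. Ginzburg and Kazhdan constructed such a theory with values in affine schemes; see \cite{Bi,CM} for accounts of their work. In type A these schemes are of finite type by \cite{BFN2}. Their chiral quantization in genus zero is given in \cite{A}.

\vskip .2cm
Section 6 of \cite{MT} poses a further problem. Let $G$ be simply laced and let $\Gamma$ be a group of its automorphisms, which we take to be diagram automorphisms, as in \cite{T}. One asks for a theory defined on surfaces with a principal $\Gamma$-bundle. A circle with holonomy $x$ should go to the group $G_x$, Langlands dual to the fixed group of $x$.

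\vskip .2cm
The closest earlier work is that of Beem and Nair \cite{BN}, who proposed vertex algebras for twisted surfaces and checked some consistency conditions. To our knowledge the equivariant theory itself has not been constructed. The difficulty is that the untwisted moment maps of a twisted surface are not dominant, so sewing is an excess intersection already in genus zero. This is known in physics as residual gauge symmetry \cite{KLLSS}.

\vskip .2cm
We solve the problem for all $G$ and $\Gamma$, including type $A_{2l}$ and the non-abelian twists of $D_4$ (Theorem \ref{main}). Our first result is an explicit definition of the ring attached to a surface, in terms of the genera of certain coverings, and the calculation of its leading terms. The second is that the leading terms determine the ring, which yields the sewing law. For $\Gamma=1$ the statement reduces to the original conjecture. We do not assume that case, but our claim of novelty concerns $\Gamma\neq1$.

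\vskip .2cm
One step of the method parallels the work of Herlemont and Ogievetsky \cite{HO}. They compare the ring of $\mathbf h$-deformed differential operators with the Weyl algebra by inverting a Vandermonde matrix and rescaling the generators by explicit products of differences $h_i-h_j$. Here, too, we invert the coroots and decompose into weights. A Vandermonde inversion gives the denominator of the top component, and the rescaled top components form a ring on which sewing can be calculated.

\vskip .2cm
Several ideas are borrowed. The filtration by top weights and the conditions on the walls are modelled on \cite{BFN1} and \cite{BFM}. The divided differences of Lemma \ref{walk} follow \cite{KK,W}. The Weyl group action is the Gelfand--Graev action in the form of \cite{GK}. Lemma \ref{gen} refines a generation theorem of Broer \cite{Br}, and Lemma \ref{fix} is an instance of Springer's theory \cite{Sp}. Related results on symplectic singularities are in \cite{Bel,Ga}.

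\vskip .2cm
The rings are defined in Section \ref{sdef}, and their leading terms are found in Section \ref{slead}. Section \ref{ssymp} treats the symplectic form. In Section \ref{ssew} we pass to surfaces and prove the theorem. Section \ref{scom} lists some consequences.

\vskip .6cm\noindent{\bf\large Notation}

\vskip .3cm\noindent
The group $G$ is complex, simple, simply laced, simply connected and pinned. Thus $\Gamma$ embeds in $\mathrm S_3$. Let $\La$ be the weight lattice and $W$ the Weyl group. Put $\h=\La\otimes\CC$ and fix an invariant scalar product on $\h$. We order $\La$ by height and break ties lexicographically. This order $\preceq$ is compatible with addition. A dominant weight $\la$ has finitely many dominant predecessors and is the largest weight in $\conv(W\la)$.

\vskip .2cm
For a subgroup $\Pi\subset\Gamma$, let $G_\Pi$ be the pinned simply connected group with weight lattice $\La^\Pi$ and Weyl group $W^\Pi$ whose simple coroots are the restrictions of those of $G$. It is dual to the group of $\Pi$-fixed points in the adjoint group $G^\vee$. The nontrivial cases are
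$$A_{2l-1}\mapsto B_l,\quad A_{2l}\mapsto C_l,\quad D_{l+1}\mapsto C_l,\quad E_6\mapsto F_4,\quad D_4\mapsto G_2\ \ (|\Pi|=3,6).$$
We write $G_x$, $\h^x,\dots$ when $\Pi=\langle x\rangle$. An element $\gamma\in\Gamma$ gives a pinned isomorphism $G_x\to G_{\gamma x\gamma^{-1}}$. The scalar product identifies $\h^\Pi$ with the Cartan subalgebra of $\g_\Pi$, and $\g_\Pi$ with its dual.

\vskip .2cm
A coroot $a$ of $G_\Pi$ is regarded as a linear function on $\h^\Pi$. Its root is $\beta_a$ and its reflection is $s_a$. Every coroot of $G$ restricts to some $a$ or $2a$, and those restricting to $a$ form one $\Pi$-orbit $\Phi_a$. If $2a$ occurs we call $a$ {\it exceptional}. This happens only in type $A_{2l}$; then $|\Phi_a|=2$ and exactly one coroot restricts to $2a$. For $\mu\in\La^\Pi$ and dominant $\la\in\La^\Pi$ set
$$\psi^\Pi_\mu:=\prod_{a>0}a^{|\pa\mu a|},\qquad H^\Pi_\la:=\CC[\h^\Pi]^{W^\Pi_\la},$$
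where $W^\Pi_\la$ is the stabilizer of $\la$.

\vskip .2cm
We use the following standard facts \cite{K,N} for each group $G_\Pi$, omitting the index. Let $e$ be the sum of the simple root vectors and $S\ni e$ the Kostant slice. There is a morphism $u$ from $\h$ to the negative unipotent subgroup such that $\xi(h):=\Ad u(h)(h+e)$ lies in $S$, and $\xi$ identifies $\h/W$ with $S$. The centralizers $J_h$ of $\xi(h)$ form a smooth commutative group scheme, and $u(h)^{-1}J_hu(h)$ lies in the Borel subgroup $B$. So a weight $\mu$ defines a character $j\mapsto j^\mu$ of $J_h$, which is the same for $(h,\mu)$ and $(wh,w\mu)$. The regular part of $\tilde\g=G\times^B\mathfrak b$ is $\g_\reg\times_{\h/W}\h$, and $(g,h)\mapsto[gu(h),h+e]$ is a $J$-torsor over it.

\vskip .2cm
Compose a Chevalley involution with an inner automorphism so that the result $\iota$ negates both nilpotent elements of the principal triple. Then $-\iota$ preserves $S$ and all invariant polynomials, so $\iota=-1$ on $S$. This property determines $\iota$. Hence $\iota$ is an involution commuting with the isomorphisms $\gamma$. It inverts $J_h$ and fixes the cocharacter $z^{2\rho^\vee}$.

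\vskip .2cm
The irreducible module $V_\la$ has a nondegenerate form with $(gv,\iota(g)v')=(v,v')$, and $\xi(h)$ is self-adjoint for it. We put $v_\la(h):=u(h)v_\la$, where $v_\la$ is a highest vector.

\section{Definition and properties of the rings}\label{sdef}
A {\it datum} consists of a subgroup $\Pi\subset\Gamma$, a $W^\Pi$-invariant function $n$ on the coroots of $G_\Pi$ with values in $\ZZ_{\geq-1}$, and elements $x_1,\dots,x_b\in\Pi$, called legs. In Sections \ref{sdef}--\ref{ssymp} we fix a datum and drop the superscript $\Pi$.

Let $T$ be the maximal torus of $G_\Pi$. Put $H=\CC[\h]$, $C=H^W$, $K=\CC(\h)$, $\Delta=\prod_{a>0}a$ and $\GG=\prod_iG_{x_i}$. Let $O_a$ be the localization of $H$ at the prime ideal $(a)$.

For $\mu\in\La$, let $N^\mu$ consist of the functions on $\GG\times\h$ such that
$$f(\dots,g_ij,\dots,h)=j^\mu f(\dots,g_i,\dots,h)\quad\text{for all $i$ and all } j\in J_h\subset G_{x_i}.$$
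For $b=0$ this means $N^\mu=H$. Set
$$R:=\bigoplus_\mu N^\mu t^\mu\subset\CC[T\times\GG\times\h],\qquad N^\mu_a:=N^\mu\otimes_HO_a,\qquad N[\la]:=(N^\la)^{W_\la},$$
where $\la$ is dominant and $W$ acts on $T$ and $\h$. For $\Pi=\langle x\rangle$ and one leg $x$, we denote $N[\la]$ by $M_x[\la]$.

The moment maps $m_i=\Ad g_i\,\xi_i(h)$ define a smooth morphism
$$P:=\GG\times\h/W\ \longrightarrow\ Y:=\{((m_i),\bar h):\ m_i\in\g_{x_i}\text{ has the same invariants as }h\}.$$
Its image $Y_\reg$ is the locus where all $m_i$ are regular. Let $X$ be the fibre product over $\h$ of the varieties $\tilde\g_{x_i}\times_{\h^{x_i}}\h$. It is projective over $Y$ and smooth over $\h$, with irreducible fibres. Let $L_\mu$ be the line bundle on $X$ whose sections transform by $\mu$ under each Borel subgroup.

\begin{lemm}\label{coh}{\rm
(i) $N^\mu=\Gamma(X,L_\mu)$ and $R\otimes_{\CC[Y]}\CC[P]=\CC[T\times\GG\times\h]$.

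(ii) The module $N[\la]$ is flat over $H_\la$, one has $N^\la=N[\la]\otimes_{H_\la}H$, and
\begin{equation}\label{tens}
N[\la]=\bigotimes_i\bigl(M_{x_i}[\la]\otimes_{H^{x_i}_\la}H_\la\bigr)\qquad(\text{product over }H_\la).
\end{equation}

(iii) Let $Z\subset Y\setminus Y_\reg$ be a closed set lying over a closed subset of codimension at least $2$ in $\h/W$. Then the local cohomology groups $H^k_Z(N^\mu)$ and $H^k_Z(N[\la])$ vanish for $k\leq2$.}
\end{lemm}
\begin{pf}
The irregular locus of $X$ lies over the walls and is a proper closed subset of each fibre of $X\to\h$. So it has codimension at least $2$, and the preimage of $Z$ has codimension at least $3$. The torsor $\GG\times\h=X\times_YP$ over the regular locus trivializes every $L_\mu$. This gives (i).

For dominant $\la$ one has $H^k(\tilde\g_x,L_\la)=0$ for $k>0$ \cite{Br}. This is also a case of Kawamata--Viehweg vanishing: $L_\la$ is nef, the canonical bundle is trivial, and $\tilde\g_x\to\g_x$ is projective and generically finite. Thus the \v Cech complex of $L_\la$ is a bounded complex of flat $\CC[\h^x]$-modules with cohomology only in degree zero. That cohomology is therefore flat and commutes with base change and tensor products. We obtain (\ref{tens}) and flatness over $H$, and also $H^{>0}(X,L_\la)=0$. The equations defining $N^\la$ have coefficients in $H_\la$, over which $H$ is free, so (ii) follows by descent.

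In (iii) we may take $\mu$ dominant, using $W$. Then $H^k_Z(N^\mu)$ is the cohomology of a line bundle on the smooth variety $X$ with supports of codimension at least $3$. Finally, $N[\la]$ is a direct summand of $N^\la$.
\end{pf}

We write elements of $R\otimes_HK$ as $F=\sum F_\mu t^\mu$. The $\mu$ with $F_\mu\neq0$ are the weights of $F$.

\begin{defi}{\rm
For a coroot $a$, let $R_a\subset R\otimes_HK$ be defined as follows. If $n(a)\geq0$, we require
$$\ord_aF_\mu\geq n(a)\,|\pa\mu a|\quad\text{for all }\mu.$$
If $n(a)=-1$, we require that for each coset $c\in\La/\ZZ\beta_a$ all coefficients of the series
\begin{equation}\label{ser}
F_c(\tau):=\sum_{\mu\in c}F_\mu\exp\bigl(\tau\pa\mu a\,a\bigr)
\end{equation}
have $\ord_a\geq0$. We set $\tilde A:=R[\Delta^{-1}]\cap\bigcap_aR_a$ and $A:=\tilde A^W$.}
\end{defi}

Let $A_{\preceq\la}$ and $A_{\prec\la}$ consist of the elements all of whose weights are $\preceq\la$ and $\prec\la$ respectively. For $p\in C$, let $D_p$ be the operator multiplying $F_\mu$ by the derivative of $p$ in the direction $\mu$. For dominant $\la$ put
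$$\Psi_\la:=\prod_{a>0}a^{\,n(a)\pa\la a}.$$
This function is $W_\la$-invariant and multiplicative in $\la$.

\begin{lemm}\label{vand}{\rm
(i) $R_a$ is a ring, integrally closed in $R\otimes_HK$ and stable under $s_a$ and all $D_p$. If $n(a)=-1$, it contains $R\otimes_HO_a$ and is stable under $a^{-1}(1-s_a)$. The ring $A$ is graded by the cosets of the root lattice.

(ii) Let $m=\pa\mu a\geq0$ and $F\in R_a$. If the weights of $F$ in $\mu+\ZZ\beta_a$ lie in the segment $[s_a\mu,\mu]$, then $\ord_aF_\mu\geq n(a)m$. In particular, $F_\la\in\Psi_\la N[\la]$ for $F\in A_{\preceq\la}$.}
\end{lemm}
\begin{pf}
For $n(a)\geq0$ the set $R_a$ is cut out by the two valuations $\min_\mu(\ord_aF_\mu\pm n(a)\pa\mu a)$, and the claims about it are clear.

Let $n(a)=-1$. The map $F\mapsto\sum_cF_c(\tau)[c]$ is a ring homomorphism. So $R_a$ is the preimage of $(\CC[\GG]\otimes O_a)[\La/\ZZ\beta_a][[\tau]]$. That ring is reduced modulo $a$, hence integrally closed in its localization at $a$. We have $(s_aF)_c=s_a(F_c)$, which is congruent to $F_c$ modulo $a$. The derivative of $p$ in the direction $\beta_a$ is divisible by $a$, so $D_p$ acts on $F_c$ as an $O_a$-linear combination of $1$ and $d/d\tau$. All the conditions respect the cosets of the root lattice. This proves (i).

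In (ii), the first $m+1$ coefficients of (\ref{ser}) form a Vandermonde system for the $F_\nu$, with nodes $z_\nu=\pa\nu a\,a$. Its inverse has denominators $\prod_{\nu\neq\mu}(z_\mu-z_\nu)$, which are constant multiples of $a^m$. For $F\in A_{\preceq\la}$ the hypothesis holds with $\mu=\la$ and every $a>0$, because the set of weights is $W$-stable.
\end{pf}

\begin{lemm}\label{disc}{\rm
Let $b\geq1$, $n\equiv-1$, and $G_{x_i}=G_\Pi$ for all $i$. Setting $t=1$ identifies $A$ with the ring of functions on $\GG\times S$ invariant under all $(j_i)\in J_h^b$ with $\prod j_i=1$. In particular, $\Spec A=G_\Pi\times S$ for $b=1$ and $\Spec A=G_\Pi\times\g_\Pi$ for $b=2$. Moreover,
\begin{equation}\label{norm}
(v_\la(h),v_\la(h))=\mathrm{const}\cdot\psi_\la,\qquad\mathrm{const}\neq0.
\end{equation}}
\end{lemm}
\begin{pf}
Off the walls $J_h$ is a torus, so there the invariant functions form $R[\Delta^{-1}]^W$. Elements of $A$ have no poles at $t=1$.

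Conversely, let $f$ be a regular invariant function. The centre of $G_\Pi$ separates its weights modulo the root lattice. The derivative along right translation by $\xi(h)$ in one leg multiplies $f_\mu$ by $(\mu,h)$. If $\mu-\nu$ is in the root lattice, then $(\mu-\nu,h)$ is a unit of $O_a$ unless $\mu-\nu\in\ZZ\beta_a$. So the coefficients of (\ref{ser}) are obtained by applying polynomials over $O_a$ in this derivative. Hence $f\in A$.

For $b=2$ the quotient is $G_\Pi\times(\g_\Pi)_\reg$, with coordinates $g_1\iota(g_2)^{-1}$ and $m_1$. Its functions extend to $G_\Pi\times\g_\Pi$.

Let $q$ be the left side of (\ref{norm}). The projector of $V_\la$ onto its $\la$-eigenline is $v\mapsto q^{-1}(v,v_\la(h))\,v_\la(h)$. By Lemma \ref{vand}(ii), applied to matrix coefficients, it becomes regular after multiplication by $\psi_\la$. Since $v_\la(h)$ vanishes nowhere, $q$ divides $\psi_\la$. The identity $u(z^2h)=z^{-2\rho^\vee}u(h)z^{2\rho^\vee}$ shows that $q$ is homogeneous of degree $\pa\la{2\rho^\vee}=\deg\psi_\la$.
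\end{pf}

For one leg, the functions $(v,gv_\la(h))$ span a submodule $\mathcal V_\la\cong V_\la^*$ of $M_x[\la]$, and $\mathcal V_\la\mathcal V_{\la'}=\mathcal V_{\la+\la'}$. The multiplicity space of $V_\la^*$ in $M_x[\la']$ consists of the $\la'$-eigenvectors of $J$ in $V_\la\otimes H^x_{\la'}$. It is zero unless $\la'$ is a weight of $V_\la$, and for $\la'=\la$ it is $H^x_\la v_\la(h)$.

The functions $(v,\iota(g)v_\la(h))$ have weight $-\la$. Pairing them with $\mathcal V_\la$ in every leg, and using (\ref{norm}) and $W$, we find for any datum that
\begin{equation}\label{unit}
N^\mu N^{-\mu}\ \text{contains a product of coroots $a$ with }\pa\mu a\neq0.
\end{equation}

\section{Leading terms}\label{slead}
We shall show that the bound of Lemma \ref{vand} is attained. Fix a dominant $\la$. Let $\delta_\la$ be the product of the coroots $a$ with $n(a)=-1$ and $\pa\la a>0$.

A {\it lift} of $y\in N^\la$ is an element $F\in\tilde A$ with $F_\la=\Psi_\la\delta_\la y$ whose other weights lie in $\conv(W\la)\setminus W\la$. If $y\in N[\la]$ has a lift $F$, then
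\begin{equation}\label{sym}
|W_\la|^{-1}\sum_{w\in W}w(F/\delta_\la)
\end{equation}
belongs to $A_{\preceq\la}$ and has $\la$-component $\Psi_\la y$. Indeed, $(1+s_a)(a^{-1}R_a)\subset R_a$ when $n(a)=-1$.

\begin{lemm}\label{walk}{\rm
Let $b=0$. Then $1\in N^\la$ has a lift which lies in
$B_a:=O_a[T][(t^{\beta_a}-1)/a]$ for every $a$ with $n(a)=-1$.}
\end{lemm}
\begin{pf}
Since $G_\Pi$ is simply connected, there is a weight $\mu$ with $\pa\mu a=1$. So Lemma \ref{vand}(i) gives $B_a\subset R_a$. On generators one sees that $s_a$ acts trivially on $B_a/aB_a$.

For $\eta\in\La\otimes\mathbb R$, let $B(\eta)$ consist of the $F\in H[\Delta^{-1}][T]$ such that
$$F\in B_a\ \text{ if }n(a)=-1,\qquad \ord_aF_\mu\geq n(a)\,|\pa\mu a-k_a(\eta)|\ \text{ if }n(a)\geq0.$$
Here $k_a(\eta)$ is the integer nearest to $\pa\eta a$, assumed unique. An affine reflection $r\mu=s_a\mu+k\beta_a$, $k\in\ZZ$, acts by $r(ft^\mu)=s_a(f)t^{r\mu}$ and maps $B(\eta)$ to $B(r\eta)$. If $n(a)=-1$ and $r\eta=\eta$, then $a^{-1}(1-r)$ preserves $B(\eta)$.

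Choose a generic dominant point $\eta_0$ near $0$, and move $\eta$ along the segment from $\la$ to $\eta_0$. Start with $F=t^\la\in B(\la)$. When $\pa\eta a$ crosses $\frac12+\ZZ$ and $n(a)\geq0$, multiply $F$ by $a^{n(a)}$. When $\pa\eta a$ crosses an integer and $n(a)=-1$, apply $a^{-1}(1-r)$, where $r$ is the reflection in the hyperplane crossed. Here $a>0$, and hyperplanes through $\la$ are ignored. The crossings occur one at a time, and $F$ stays in $B(\eta)$.

The polytopes $\eta+\conv W(\la-\eta)$ grow by homotheties with centre $\la$. At a crossing the current polytope is $r$-stable. So it always contains the weights of $F$. Its vertex $r\la$ lies in none of the earlier polytopes. Hence $a^{-1}(1-r)$ divides $F_\la$ by $a$, and at the end $F_\la=\Psi_\la\delta_\la$.

For small $\eta_0$, the lattice points of the last polytope lie in $\conv(W\la)$. A point $w\la\neq\la$ is not among them, since it is farther from $\eta_0$ than $\la$ is.
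\end{pf}

Consider the condition
\begin{equation}\label{mult}
N^\mu_aN^\nu_a=N^{\mu+\nu}_a\quad\text{whenever }\pa\mu a\geq0\text{ and }\pa\nu a\geq0.
\end{equation}
Lemma \ref{gen} will show that it always holds.

\begin{prop}\label{lead}{\rm
If (\ref{mult}) holds, then $F\mapsto\Psi_\la^{-1}F_\la$ is an isomorphism $A_{\preceq\la}/A_{\prec\la}\to N[\la]$ for every dominant $\la$.}
\end{prop}
\begin{pf}
Let $I$ be the image and $Q=N[\la]/I$. We prove $Q=0$ by induction on $\la$. Take $y\in N[\la]$ and let $Z\subset Y$ be the support of its class in $Q$.

First, $Z$ does not meet $Y_\reg$. To see this, make the flat base change $\CC[Y]\to\CC[P]$, which commutes with the intersections and invariants defining $A$. By Lemma \ref{coh}(i), $N^\mu$ becomes $\CC[\GG]\otimes H$. For $n(a)=-1$, the extended ring $R_a$ contains all $t^\mu$ and is stable under $a^{-1}(1-s_a)$, so it contains $B_a$. Now Lemma \ref{walk} and (\ref{sym}) give $Q\otimes\CC[P]=0$.

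Next, consider the ideal of all $f\in H$ such that $fy$ has a lift. It contains a power of $\Delta$. We claim that it lies in no ideal $(a)$, $a>0$. Let $m=\pa\la a$. If $n(a)\geq0$ or $m=0$, then $a^{n(a)m}yt^\la\in R_a$. Otherwise, by (\ref{mult}), $yt^\la$ is a sum of products $y_1\cdots y_m$ with $y_k\in N_a^{\mu_k}t^{\mu_k}$ and $\pa{\mu_k}a=1$. Replace each product by
$$y_1\prod_{k\geq2}\frac{y_k-s_ay_k}{a}\in R_a.$$
The sum has $\la$-component $a^{1-m}y$ and weights in the half-open segment $(s_a\la,\la]$. In both cases, multiplication by a suitable polynomial prime to $a$ puts the element in $\tilde A$ and proves the claim. Intersecting the ideal with $C$ and using (\ref{sym}), we see that $Z$ lies over a set of codimension at least $2$.

Thus Lemma \ref{coh}(iii) applies to $Z$. By induction, $H^2_Z(A_{\prec\la})=0$. The module $E=\bigoplus_{\mu\preceq\la}N^\mu[\Delta^{-1}]t^\mu$ has $H^1_Z(E)=0$. The quotient $E/A_{\preceq\la}$ embeds in a finite sum of modules $R[\Delta^{-1}]$ and $(R\otimes K)/R_a$. These have no sections supported on $Z$, since the ideal of $Z$ contains an element of $C$ prime to $a$. Therefore $H^1_Z(A_{\preceq\la})=0$. It follows that $H^1_Z(I)=0$ and $H^0_Z(Q)=0$. Hence $y\in I$.
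\end{pf}

\begin{lemm}\label{gen}{\rm
The $\CC[\g_x]$-module $M_x[\la]$ is generated by $\mathcal V_\la$. Condition (\ref{mult}) holds for every datum, and $A$ is finitely generated.}
\end{lemm}
\begin{pf}
By (\ref{unit}), condition (\ref{mult}) is unchanged if a weight orthogonal to $a$ is added to $\mu$ and $\nu$. A large generic such weight puts both in one closed chamber. Using $W$ and (\ref{tens}), we may assume that $\mu,\nu$ are dominant and that there is one leg $x$.

Suppose first that $G_x=G_\Pi$. Over $O_a$, the fibres of $X\to Y$ have dimension at most $1$, so $H^2$ of coherent sheaves vanishes. Choose a surjection $\mathcal O^k\to L_\mu$ which is onto on global sections. Its kernel $\mathcal K$ has $H^1(\mathcal K)=0$, because $H^1(\mathcal O)=0$. The sheaf $\mathcal K\otimes L_\nu$ is a quotient of a sum of copies of $\mathcal K$, so its $H^1$ vanishes too. This gives (\ref{mult}).

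Proposition \ref{lead} now applies to the ring $\CC[G_x\times\g_x]$ of Lemma \ref{disc}. Its $V_\la^*$-isotypic component for the second leg lies in $A_{\preceq\la}$ and has multiplicity space $V_\la^*\otimes\CC[\g_x]$. The corresponding multiplicity space in $M_x[\la]\otimes_{H^x_\la}M_x[\la]$ is $M_x[\la]$. So $M_x[\la]$ is generated by one copy of $V_\la^*$, necessarily $f\mathcal V_\la$ with $f\in H^x_\la$. Then $fM_x[\la]=M_x[\la]$, so $fH^x_\la=H^x_\la$ and $f$ is constant.

Since $\mathcal V_\mu\mathcal V_\nu=\mathcal V_{\mu+\nu}$, condition (\ref{mult}) follows for all data. Also, the sum of the $N^\la$ over dominant $\la$ is generated as a ring by $\CC[Y]$, $H$ and the spaces $\bigotimes_i\mathcal V_\varpi$, with $\varpi$ a fundamental weight of $G_\Pi$. It is thus finitely generated and finite over $\operatorname{gr}A=\bigoplus N[\la]$. By the Artin--Tate lemma $\operatorname{gr}A$ is finitely generated, and so is $A$.
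\end{pf}

\begin{prop}\label{rigid}{\rm
Let $A'\subset R[\Delta^{-1}]^W$ be a $C$-subalgebra stable under all $D_p$. Suppose that the $\la$-components of the elements of $A'_{\preceq\la}$ form $\Psi_\la N[\la]$ for every dominant $\la$. Suppose also that one of the following holds:

(a) $A'$ is graded by the cosets of the root lattice;\qquad (b) $A'\subset R$.

\noindent Then $A'=A$.}
\end{prop}
\begin{pf}
The leading terms agree, so it suffices to prove $A\subset A'$. The $C$-module $A'$ is filtered by flat modules. Hence it is flat and equals the intersection of its localizations at primes of height one. So it suffices to prove $A\subset A'\otimes_CO$ when $O$ is the localization of $H$ at a prime of height one.

Off the walls the differentials $dp$ span the cotangent space. So polynomials in the $D_p$ over $O$ separate any finite set of weights. Then $A'\otimes O$ contains $R\otimes_HO$, which contains $A$.

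Let $O=O_a$ and $s=s_a$. The ring $R_a^{\,s}$, which contains $A$, is generated by
\begin{equation}\label{locgen}
(N^\nu_a)^st^\nu\ \ \text{with }\pa\nu a=0,\qquad (1+s)(a^{n(a)}yt^\mu)\ \ \text{with }y\in N^\mu_a,\ \pa\mu a=1.
\end{equation}
Indeed, take an invariant element whose weights lie in one coset of $\ZZ\beta_a$. By Lemma \ref{vand}(ii) and (\ref{mult}), its two extreme components can be cancelled by a polynomial in these generators. Repeating this exhausts the element.

Take $p(h)=(h,h)$. Polynomials in $D_p$ over $O_a$ separate the lines $\mu+\QQ\beta_a$. On each line they also give the operator $\mathsf D$ which multiplies $F_\mu$ by $\pa\mu a\,a$; it commutes with $s$. If $\mu\in W\la$, the weights of $A'_{\preceq\la}$ on the line through $\mu$ lie in $[s\mu,\mu]$.

For $\pa\nu a=0$ this gives $N^\nu_at^\nu\subset A'\otimes O$. For $\pa\mu a=1$ it gives $F\in A'\otimes O$ with weights in $[s\mu,\mu]$ and $F_\mu=a^{n(a)}y$. Write $F=F'+aF''$ with $s$-invariant $F',F''\in A'\otimes O$. Then $F'+\mathsf DF''$ is $s$-invariant and has the same $\mu$-component. It differs from the generator in (\ref{locgen}) at most by a term of weight $\nu=\mu-\beta_a/2$. In case (a) this term can be split off, since $\beta_a/2$ is not in the root lattice. In case (b) it lies in $N^\nu_at^\nu$. So $A'\otimes O$ contains all the generators (\ref{locgen}).
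\end{pf}

\section{Symplectic structure}\label{ssymp}
Let the Borel subgroups $B_i\subset G_{x_i}$ act on $T\times\GG$ by right translation on $G_{x_i}$ and by inverse translation on $T$. The cotangent bundle $\mathcal T$ of $(T\times\GG)/\prod B_i$ is a $T$-torsor over $X$, and $\CC[\mathcal T]=R$. Thus $R$ is a normal Poisson domain.

The map $(t,g_i,h)\mapsto[t,g_iu_i(h),h+e_i]$ pulls the Liouville form of $\mathcal T$ back to
\begin{equation}\label{liou}
\vartheta=\pa h{t^{-1}dt}+\sum_i(\xi_i(h),g_i^{-1}dg_i)
\end{equation}
plus the closed form $\sum_i(e_i,u_i^{-1}du_i)$. So the symplectic form $\omega=d\vartheta$ is $W$-invariant, and the $m_i$ are moment maps. The action
\begin{equation}\label{scal}
z\cdot(t,g_i,h)=(t,g_iz^{2\rho_i^\vee},z^2h)
\end{equation}
of $\CC^\times$ preserves $A$, commutes with $\GG$ and multiplies $\omega$ by $z^2$.

\begin{prop}\label{symp}{\rm
The ring $A$ is a normal Poisson algebra, and $\Spec A$ has symplectic singularities in the sense of \cite{Bea}.}
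\end{prop}
\begin{pf}
Normality follows from Lemma \ref{vand}(i). We check that each $R_a^{\,s_a}$ is closed under the bracket.

Let $n=n(a)\geq0$, and let $y,y'\in R\otimes O_a$ have weights on which $a$ takes the values $m,m'$. Then
$$\{a^{n|m|}y,\,a^{n|m'|}y'\}=a^{n(|m|+|m'|)}\bigl(\{y,y'\}\pm n(|m|m'-|m'|m)\,a^{-1}yy'\bigr).$$
The last term vanishes unless $n\geq1$ and $mm'<0$, and then $|m|+|m'|\geq|m+m'|+2$.

Let $n(a)=-1$ and $b\geq1$. By Lemma \ref{fix} below, $P$ is a smooth subvariety of the symplectic variety $\prod(G_{x_i}\times S_{x_i})$. It is coisotropic, being defined by functions on the slices. So at $t=1$ the bracket of two functions without poles on $P$ has no poles. The map $\h/s_a\to\h/W$ is \'etale at the generic point of the wall, so this applies to elements of $R_a^{\,s_a}$ with weights in one coset each. It gives the condition on the constant term of (\ref{ser}). The other coefficients are obtained by taking brackets with $a^2$.

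For $b=0$, substitute $t^\mu=t_0^\mu\exp(\tau\pa\mu a\,a)$ with $t_0\in\ker\beta_a$. Then $F$ becomes $\sum_ct_0^cF_c(\tau)$, and $\omega$ becomes $d\pa h{t_0^{-1}dt_0}+\frac12d(a^2)\wedge d\tau$. This form is nondegenerate over $\h/s_a$, and the claim follows.

It remains to show that $\omega$ is regular at every divisorial valuation which is nonnegative on $A$. Nondegeneracy on the smooth locus then follows, since the inverse of $\omega$ is regular. A pole persists under finite pull-back, so we may work with a divisorial valuation $v$ of $\CC(\mathcal T)$.

For large $k$, the ring $\bigoplus\psi_\mu^kN^\mu t^\mu$ is a $W$-stable subring of $\tilde A$. It is integral over $A$, so $v$ is nonnegative on it. In particular $v$ has a centre on $X$. Trivialize $\mathcal T$ near this centre, with fibre coordinate $t'$. Define a cocharacter $\zeta$ by $v(t'^\mu)=\pa\mu\zeta$, and let $\pi$ be a uniformizer. Modulo regular forms,
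$$\omega=d\pa h\zeta\wedge d\pi/\pi.$$
Let $\mu$ be orthogonal to all coroots with $v(a)>0$. Then $v\geq0$ on both spaces $N^{\pm\mu}t^{\pm\mu}$, and by (\ref{unit}) each contains an element with $v=0$. On these spaces $v\geq\pm\pa\mu\zeta$, so $\pa\mu\zeta=0$. Hence $\zeta$ is a linear combination of coroots with $v(a)>0$. So $\pi$ divides $\pa h\zeta$, and $\omega$ is regular.
\end{pf}

\section{Sewing of surfaces}\label{ssew}
We restore the superscripts. Let $\Sigma$ be a connected compact oriented surface with a principal $\Gamma$-bundle. Over each boundary circle a point of the total space is marked; it determines the holonomy $x_i\in\Gamma$.

Choose a component of the total space and let $\Pi$ be its stabilizer. Move each marked point into this component by an element of $\Gamma$, identifying the groups $G_{x_i}$ by the corresponding isomorphism. Then $x_i\in\Pi$. Let $\Sigma_a\to\Sigma$ be the connected covering associated with the $\Pi$-set $\Phi_a$. Write $\epsilon$ for the genus minus one, and set
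\begin{equation}\label{nn}
n(a):=\begin{cases}\epsilon(\Sigma_a)&\text{if $a$ is not exceptional},\\ 3\epsilon(\Sigma_a)-2\epsilon(\Sigma)&\text{if $a$ is exceptional}.\end{cases}
\end{equation}
By the Riemann--Hurwitz formula, $n(a)\geq\epsilon(\Sigma)\geq-1$. We thus obtain a datum, and we denote its ring by $A(\Sigma)$.

Other choices conjugate the whole datum, or conjugate one leg by an element of $\Pi$. Since $\Pi$ acts trivially on $\h^\Pi$, they give the same ring with the same group action.

Two boundary circles with holonomies $x$ and $x^{-1}$ can be sewn so that the marked points match. Let $g',g''\in G_x$ and $m',m''$ be the variables of these two legs. Let $g\in G_x$ act by $(g',g'')\mapsto(gg',\iota(g)g'')$, and put
$$\Red E:=\bigl(E/(m'+\iota m'')E\bigr)^{G_x}.$$
This functor is right exact and commutes with direct limits.

\begin{theo}\label{main}{\rm
(i) $\Spec A(\Sigma)$ is a normal affine variety with symplectic singularities. It has a Hamiltonian action of $\prod G_{x_i}$ and a commuting action of $\CC^\times$ of weight $2$ on the symplectic form.

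(ii) The disc gives $G\times S$. The product cylinder over a circle with holonomy $x$ gives $T^*G_x$.

(iii) If $\Sigma$ is obtained by sewing $\Sigma_1$ to $\Sigma_2$, or $\Sigma_1$ to itself, along one circle, then
$$A(\Sigma)\cong\Red\bigl(A(\Sigma_1)\otimes A(\Sigma_2)\bigr),\qquad\text{respectively}\qquad A(\Sigma)\cong\Red A(\Sigma_1).$$
These isomorphisms respect the brackets, the gradings, the group actions and the moment maps.}
\end{theo}

Assign products to disconnected surfaces, and twist the actions at outgoing circles by $\iota$. Cylinders become identity morphisms, and composition along several circles follows from (iii) by reduction in stages. So the theorem gives a symmetric monoidal functor on bordisms with $\Gamma$-bundles which sends the circle with holonomy $x$ to $G_x$. This is the required equivariant theory.

We need three lemmas.

\begin{lemm}\label{fix}{\rm
For dominant $\la\in\La^\Pi$, the map $\h^\Pi/W^\Pi_\la\to\h/W_\la$ is an isomorphism onto the $\Pi$-fixed subscheme.}
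\end{lemm}
\begin{pf}
Choose a $\Pi$-stable space of homogeneous generators of $\CC[\h]^{W_\la}$. It shows that the fixed subscheme is an affine space. The map $\h\to\h/W_\la$ is \'etale at the fixed point $\rho$, so this space has dimension $\dim\h^\Pi$. Our map is finite, hence onto. If $h$ and $wh$ are regular and $\Pi$-fixed, then $w$ commutes with $\Pi$. So the map is birational, and therefore an isomorphism.
\end{pf}

\begin{lemm}\label{edge}{\rm
One has $\Red(M_x[\la]\otimes M_x[\la'])=0$ for $\la\neq\la'$. For $\la=\la'$, restriction to $g'=g''=1$, $h'=h''$ identifies this $H^x_\la$-bimodule with $\psi^x_\la H^x_\la$.}
\end{lemm}
\begin{pf}
By Lemma \ref{gen}, the module is a quotient of $(\mathcal V_\la\otimes M_x[\la'])^{G_x}$, which is the multiplicity space of $V_\la^*$ in $M_x[\la']$. So it vanishes unless $\la'\preceq\la$, and by symmetry unless $\la=\la'$. In that case it is generated over the second copy of $H^x_\la$ by $(g'v_\la(h'),g''v_\la(h''))$. By (\ref{norm}) this generator restricts to a nonzero multiple of $\psi^x_\la$. Hence restriction is injective with the stated image.
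\end{pf}

In (iii) of the theorem, let $\Pi_k$ be the group of $\Sigma_k$. For two surfaces, choose the components containing the sewn marked points; then $\Pi=\langle\Pi_1,\Pi_2\rangle$. For one surface, choose the component containing the first sewn point. The second leg then becomes $\gamma x^{-1}\gamma^{-1}$ for some $\gamma\in\Gamma$, and $\Pi=\langle\Pi_1,\gamma\rangle$. When we identify its group with $G_x$, the pair $(h,\mu)$ in that leg becomes $(\gamma^{-1}h,\gamma^{-1}\mu)$.

\begin{lemm}\label{genus}{\rm
For dominant $\la\in\La^\Pi$, the restriction of $\psi^x_\la\prod_k\Psi_\la(\Sigma_k)$ to $\h^\Pi$ is a nonzero constant multiple of $\Psi_\la(\Sigma)$.}
\end{lemm}
\begin{pf}
We compare the exponents of $a^{\pa\la a}$. Let $a$ be non-exceptional. The coroots of $G_{\Pi_k}$ restricting to $a$ correspond to the $\Pi_k$-orbits in $\Phi_a$, that is, to the components of $\Sigma_a$ over $\Sigma_k$. Those of $G_x$ correspond to the circles over the seam. Finally, $\epsilon(\Sigma_a)$ is the sum of $\epsilon$ over these components plus the number of these circles.

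Let $a$ be exceptional. A piece with $\Pi_k=\Pi$ contributes its own value (\ref{nn}). A piece with $\Pi_k=1$ contributes $(1+1+2)\epsilon(\Sigma_k)=3\cdot2\epsilon(\Sigma_k)-2\epsilon(\Sigma_k)$. The seam contributes $4=3\cdot2-2$ if $x=1$, and $1=3-2$ otherwise. The sum is again (\ref{nn}).
\end{pf}

\noindent{\it Proof of Theorem \ref{main}.} Part (i) follows from Lemma \ref{gen} and Proposition \ref{symp}. Part (ii) follows from Lemma \ref{disc}. For the cylinder, (\ref{liou}) at $t=1$ equals $(m_1,dg\,g^{-1})$ with $g=g_1\iota(g_2)^{-1}$, which is the Liouville form of $T^*G_x$.

For (iii), let $E$ be the ring to be reduced. Below, $R$ and $N[\la]$ refer to $\Sigma$.

\vskip .2cm\noindent{\it The map.} Restrict an element of $E^{G_x}$ to $g'=g''=1$ and $h\in\h^\Pi$, with the same $h$ for both surfaces if there are two. This is possible since generic points of $\h^\Pi$ are regular. By invariance under $J_h\subset G_x$, a component survives only if its weights in the two legs agree. Its weight then lies in $\La^\Pi$. Since $\xi+\iota\xi=0$, we obtain a homomorphism
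$$\varrho\colon\Red E\to R[\Delta^{-1}]^{W^\Pi}.$$
It respects the remaining group actions and moment maps. It respects (\ref{scal}) because $\iota$ fixes $z^{2\rho^\vee}$.

\vskip .2cm\noindent{\it Leading terms.} Filter $E$ by $E_{\preceq\la}=\bigotimes_kA(\Sigma_k)_{\preceq\la}$. By Proposition \ref{lead}, (\ref{tens}) and Lemma \ref{edge}, the module $\Red(E_{\preceq\la}/E_{\prec\la})$ vanishes unless $\la\in\La^\Pi$. For such $\la$, it is obtained from the modules (\ref{tens}) by deleting the two legs and equating the two actions of $H^x_\la$.

For two surfaces, the base of this module is the scheme-theoretic intersection of $\Spec H^{\Pi_1}_\la$ and $\Spec H^{\Pi_2}_\la$. For one surface, it is the $\gamma$-fixed part of $\Spec H^{\Pi_1}_\la$. By Lemma \ref{fix}, in both cases it is $\Spec H^\Pi_\la$. So we have an exact sequence
$$\Red E_{\prec\la}\to\Red E_{\preceq\la}\to N[\la]\to0.$$
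If $F\in\Red E_{\preceq\la}$ maps to $y$, then $\varrho(F)$ has weights $\preceq\la$. By Lemmas \ref{edge} and \ref{genus}, its $\la$-component is a nonzero constant times $\Psi_\la(\Sigma)y$. By induction on $\la$, the map $\varrho$ is injective and its image $A'$ has the same leading terms as $A(\Sigma)$.

\vskip .2cm\noindent{\it The image.} We apply Proposition \ref{rigid}. The ring $A'$ is stable under the $D_p$, because $\varrho$ intertwines these operators and $H_0^{\Pi_1}\to H_0^\Pi$ is onto.

For two surfaces we check (a). If $\Pi=\Pi_k$ for some $k$, the grading comes from $A(\Sigma_k)$. Otherwise $\Pi=\mathrm S_3$ and $G_\Pi$ has type $G_2$, so the condition is empty.

For one surface we check (b). An element $F\in E^{G_x}$ is a regular function at $t=1$. By the Peter--Weyl theorem it equals
$$\sum_V\operatorname{tr}_V\bigl(\varphi_V\,\iota(g'')^{-1}g'\bigr),$$
where $\varphi_V\in\operatorname{End}V$ depends regularly on $h$ and on the other legs. Restrict to $\h^\Pi$. For $\mu\in\La^\Pi$, let $\pi_\mu$ be the projector of $V$ onto the $\mu$-eigenspace of $J_h$. The function $F_\mu$ is the component of weight $\mu$ in either leg, so $\pi_\mu\varphi_V=\varphi_V\pi_\mu$. Therefore $\varphi_V$ preserves the lattice $(V\otimes O_a)\cap\operatorname{im}\pi_\mu$, with scalars extended to functions of the other legs. Its trace on this lattice has no pole along $a$. These traces add up to $\varrho(F)_\mu$, so $\varrho(F)\in R$.

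In both cases $A'=A(\Sigma)$.

\vskip .2cm\noindent{\it The bracket.} It suffices to work off the walls, where $\Spec E$ is a symplectic manifold. There the equation $m'+\iota m''=0$ forces the invariants of the two legs to agree. By Lemma \ref{fix} we may then take $h\in\h^\Pi$, and $g'=\iota(g'')j$ with $j\in J_h$. The factor $j$ can be absorbed in $t$. So the zero level is swept out by the points with $g''=\iota(g')$ and $h\in\h^\Pi$.

On these points the two legs cancel in (\ref{liou}). What remains is the pull-back of the form (\ref{liou}) for $\Sigma$, and an invariant $F$ is the pull-back of $\varrho(F)$. The Hamiltonian vector field of an invariant function is tangent to the zero level. It therefore projects to the Hamiltonian vector field of $\varrho(F)$, and $\varrho$ preserves the bracket. \hfill$\square$

\section{Comments}\label{scom}

\paragraph{1.} Suppose that $\Sigma$ has nonempty boundary. By Proposition \ref{lead} and Lemmas \ref{gen} and \ref{fix}, the ring $A(\Sigma)$ is generated by the moment maps, of degree $2$, and by one copy of $\bigotimes_iV_\varpi^*$ for each fundamental weight $\varpi$ of $G_\Pi$. The degree of this copy is
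$$\sum_i\pa\varpi{2\rho_i^\vee}+2\sum_{a>0}n(a)\pa\varpi a.$$

\paragraph{2.} Let $G=\mathrm{SL}_3$ and $x\neq1$, so that $G_x=\mathrm{SL}_2$. The pair of pants with holonomies $(1,x,x)$ has $n=-1$. Its extra generators form $\mathbf 8\otimes\mathbf 2\otimes\mathbf 2$, in degree $4$. The sphere with four holonomies $x$ has $n=2$, and its extra generators form $\mathbf 2^{\otimes4}$, in degree $8$. Its ring is a proper subring of the Ginzburg--Kazhdan ring of $\mathrm{SL}_2$ with four legs. So the exponents (\ref{nn}) are needed already in genus zero.

\paragraph{3.} If $\Sigma$ has positive genus, then $n\geq0$ and
$$A(\Sigma)=\Bigl(\bigoplus_{\mu\in\La^\Pi}\ \prod_{a>0}a^{\,n(a)|\pa\mu a|}\,N^\mu t^\mu\Bigr)^{W^\Pi}.$$
For a closed torus $n=0$. Hence the reduction of $T^*G$ by $\gamma$-twisted conjugation is reduced and equals $T^*T/W^\gamma$, where $T$ is the maximal torus of $G_\gamma$. For $\gamma=1$, reducedness statements of this kind were obtained by other means in \cite{LNY}.

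\paragraph{4.} Theorem \ref{main} settles the mathematical existence problem. It makes no assertion about the identification of these varieties with the Higgs branches of physical theories.

\end{document}
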